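\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\ba}{\mathbf{a}}
\DeclareMathOperator{\grad}{grad}

\title[Singularities of the $L^2$ Curvature Flow]{Closed Four-Dimensional $L^2$ Curvature Flows with Singularities Modeled on the Schwarzschild Metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the gradient flow of $\int|Rm|^2$ can become singular in finite time on closed four-manifolds, including the sphere. On suitable manifolds the initial energy can be arbitrarily small, which disproves the four-dimensional case of Streets' long-time existence conjecture. For each integer $k\ge1$, we obtain a solution whose curvature blows up at the rate $(T-t)^{-k}|\log(T-t)|^{2k/(2k-1)}$.
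\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A family of metrics $\{g(t)\}_{t\in[0,T)}$ on a closed manifold $M^n$ solves the \emph{$L^2$ curvature flow} if
\begin{equation}\label{flow}
\partial_tg=-\grad\cl F,\qquad \cl F(g)=\frac12\int_M|Rm|^2\,dV.
\end{equation}
This fourth-order equation is the Riemannian counterpart of the Yang--Mills flow. When $n\ge5$, round spheres shrink to points in finite time. Dimension four is critical. There $\cl F$ is scale invariant, and its critical points include all Einstein metrics and all scalar-flat, locally conformally flat metrics.

A basic question is whether \eqref{flow} can become singular in finite time when $n\le4$. The Yang--Mills flow cannot, by work of R{\aa}de \cite{Rade}, Struwe \cite{Struwe} and Waldron \cite{Waldron}. Guided by the first two of these results, Streets \cite{Str13b,Str16} conjectured that solutions of \eqref{flow} exist for all time if $n\le3$, and also if $n=4$ and the initial energy lies below a universal constant. He proved this for surfaces \cite{Str13a} and for $SO(3)$-invariant metrics on $\Sp^3$ \cite{Str13b}. In dimension four, long-time existence is known under integral pinching hypotheses \cite{Str11,Bour}, and any singularity must involve collapse or concentration of curvature \cite{Str16}. To our knowledge, no finite-time singularity has been found in dimension four, at any energy.

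In this article, we construct such singularities and determine their blow-up rates. The group $O(4)\times\mathbb Z_2$ acts on $\Sp^4$ and on $\Sp^1\times\Sp^3$, with $\mathbb Z_2$ acting by reflection across a three-sphere $\Sigma$. We call invariant metrics \emph{symmetric}.

\begin{thm}\label{main}
Let $M=\Sp^4$ or $\Sp^1\times\Sp^3$, let $k\ge1$ be an integer, and let $\eta>0$. There is a smooth symmetric solution $\{g(t)\}_{t\in[0,T)}$ of \eqref{flow} on $M$, with $T<\infty$, such that:
\begin{enumerate}
\item for some $c>0$, the radius $\lambda(t)$ of $\Sigma$ satisfies
$$\lambda(t)^2=(c+o(1))\,\frac{(T-t)^k}{|\log(T-t)|^{2k/(2k-1)}}\qquad\text{as }t\nearrow T,$$
\item $C^{-1}\le\lambda(t)^2\sup_M|Rm|_{g(t)}\le C$ for some constant $C$,
\item the metrics $\lambda(t)^{-2}g(t)$, based at a point of $\Sigma$, converge in the smooth pointed Cheeger--Gromov sense to the Riemannian Schwarzschild metric $\cosh^2y\,(dy^2+g_{\Sp^3})$ on $\R\times\Sp^3$, and
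\item $\int_M|Rm|^2dV$ is less than $192\pi^2+\eta$ if $M=\Sp^4$, and less than $128\pi^2+\eta$ if $M=\Sp^1\times\Sp^3$.
\end{enumerate}
\end{thm}

The solutions on $\Sp^1\times\Sp^3$ descend to $\Sp^1\times(\Sp^3/\mathbb Z_d)$ for every free linear action of $\mathbb Z_d$, and this divides the energy by $d$. Hence the four-dimensional case of the conjecture fails.

\begin{cor}
For every $\eta>0$, there is a closed Riemannian four-manifold with $\int|Rm|^2dV<\eta$ whose $L^2$ curvature flow becomes singular in finite time.
\end{cor}

These quotients collapse as $d\to\infty$, so there is no conflict with the smoothing theorem for noncollapsed metrics in \cite{Str16}. We do not address the three-dimensional case of the conjecture. The constant $128\pi^2$ is optimal among symmetric metrics (Remark \ref{sharp}).

Our metrics are locally conformally flat. After a linear change of time, they therefore solve the gradient flow of $\int(a|W|^2+bR^2)\,dV$ for any $a\in\R$ and $b>0$. In particular, the gradient flow of $\int|Rc|^2dV$ also forms finite-time singularities in dimension four.

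The method is taken from Stolarski's construction of Ricci flow singularities \cite{Stolarski}. One grafts a noncompact model into a closed manifold, confines the rescaled flow to a shrinking box, and selects the finitely many unstable modes by a topological argument in the manner of Wa\.zewski \cite{Waz}. See \cite{AV} for an earlier use of this scheme and \cite{CLSZ,SS} for recent ones. The exponents in Theorem \ref{main} coincide with those for the corotational harmonic map flow, predicted in \cite{BHK} and established by Rapha\"el and Schweyer \cite{RS}. Finite-time singularities of other fourth-order geometric flows have recently been obtained for surface diffusion \cite{Wheeler}, the Calabi flow on $\mathbb{CP}^{10}$ \cite{OAI}, and the conformal Chern--Calabi flow on complex three-tori \cite{CMS}.

The paper is organized as follows. Section \ref{prelim} collects facts about symmetric solutions and the biharmonic heat equation. Section \ref{strategy} explains the strategy, and Section \ref{setup} defines the initial data and the box. Section \ref{ests} estimates the geometry near the neck, Section \ref{energy} proves a weighted energy inequality, and Section \ref{modes} derives equations for the modes. Section \ref{proof} proves Theorem \ref{main}. Appendix \ref{constants} records the order in which the constants are chosen.

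\section{Preliminaries on the $L^2$ Curvature Flow}\label{prelim}

We use the following general results. See also \cite{BH} for uniqueness.

\begin{thm}[Streets \cite{Str08,Str13a}]\label{streets}
Every smooth metric on a closed manifold $M^n$ is the initial value of a unique maximal solution $\{g(t)\}_{t\in[0,T)}$ of \eqref{flow}. If $T<\infty$, then the curvature is unbounded. If $|Rm|\le K$ on $M\times[0,t]$, then at time $t$
\begin{equation}\label{smoothing}
|\nabla^jRm|\le C(n,j)\,(K+t^{-1/2})^{1+j/2}\qquad\text{for all }j\ge1.
\end{equation}
\end{thm}

By uniqueness, the flow preserves isometries. The equation is strictly parabolic after DeTurck's trick, so solutions depend continuously in $C^\infty$ on their initial data, on compact subintervals of the interval of existence.

From now on $n=4$. Set $S=R/6$, and for a function $\phi$ let
$$\cl L\phi=(\Delta\phi)g-\nabla^2\phi+\phi\,(Rc-\tfrac14Rg).$$
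The variation formula for scalar curvature shows that, for any fixed function $\chi$ and any family of metrics,
\begin{equation}\label{variation}
\frac d{dt}\int_M\chi S^2\,dV=-\frac13\int_M\langle\partial_tg,\cl L(\chi S)\rangle\,dV.
\end{equation}
By the Chern--Gauss--Bonnet formula, $\cl F-\int(|W|^2+6S^2)\,dV$ is a topological constant. For locally conformally flat metrics, \eqref{flow} therefore reads
$$\partial_tg=2\cl LS.$$
Since the trace of $\cl LS$ is $3\Delta S$, the volume is constant.

\subsection{Symmetric Metrics}
On one side of $\Sigma$, a symmetric metric has the form
$$g=ds^2+f^2g_{\Sp^3}=f^2(dy^2+g_{\Sp^3}),\qquad 0\le y\le y_{\max},$$
where $\Sigma=\{y=0\}$. In particular, it is locally conformally flat. Primes denote $y$-derivatives. Define
$$\lambda=f(0),\qquad m=\lambda^2,\qquad u=\frac{f'}f=\frac{df}{ds},\qquad\mu=1-u^2,\qquad v=f^2S.$$
By reflection symmetry, $u(0)=S'(0)=0$. On $\Sp^1\times\Sp^3$ we have $y_{\max}<\infty$ and $u(y_{\max})=0$. On $\Sp^4$ we have $y_{\max}=\infty$ and $u(y_{\max})=-1$.

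The radial and tangential sectional curvatures are $-u'/f^2$ and $\mu/f^2$, and $S$ is their sum. Thus
\begin{equation}\label{ode}
u'=\mu-v,\qquad(f^2\mu)'=2f^2uv,
\end{equation}
and
$$\int_M|Rm|^2dV=48\pi^2E,\qquad E=\int_0^{y_{\max}}(u'^2+\mu^2)\,dy.$$
For an invariant function $\phi$, the radial and tangential eigenvalues of $f^2\cl L\phi$ are
\begin{equation}\label{PQ}
\cl P\phi=3u\phi'+\tfrac32(v-2\mu)\phi,\qquad\cl Q\phi=\phi''+u\phi'-\tfrac12(v-2\mu)\phi.
\end{equation}
Write $P=\cl PS$ and $Q=\cl QS$. At a fixed point of $M$, the flow is
\begin{equation}\label{symflow}
\partial_t(ds)=f^{-2}P\,ds,\qquad\partial_tf=f^{-1}Q.
\end{equation}
We also note that
\begin{equation}\label{trace}
(f^2S')'=\tfrac13f^2(P+3Q).
\end{equation}

\subsection{Metrics with One Neck}
Let $E_0=8/3$ if $M=\Sp^1\times\Sp^3$, and $E_0=4$ if $M=\Sp^4$. Put $h(u)=2\int_0^u|1-x^2|\,dx$, so that $h(\pm1)=\pm4/3$. Fix a small absolute constant $\epsilon>0$, then $y_1\ge1$ with $h(\tanh y_1)>4/3-\epsilon$, and then a much smaller constant $\delta>0$.

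\begin{definition}
A symmetric metric is \emph{admissible} if
$$E<E_0+\epsilon,\qquad\int_0^{y_{\max}}f^4dy>\tfrac12,\qquad\lambda<\delta,\qquad y_{\max}>y_1,$$
and $|u-\tanh y|<\delta$ on $[0,y_1]$.
\end{definition}

\begin{lem}\label{coarse}
There is $r_0=r_0(\epsilon)>0$ such that every admissible metric has points $y_1<y_2<y_3\le y_{\max}$ with the following properties:
\begin{enumerate}
\item $\frac12\le u\le2$ on $[y_1,y_2]$, and $|u|\le2$ everywhere,
\item $f>2r_0$ on $[y_2,y_3]$, and
\item on $\Sp^1\times\Sp^3$, $y_3=y_{\max}$, while on $\Sp^4$, $u\le-\frac12$ on $[y_3,\infty)$ and $\int_{y_3}^\infty(u'^2+\mu^2)\,dy\le4\epsilon$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\phi=h\circ u$. As in the Modica--Mortola inequality, $|\phi'|\le u'^2+\mu^2$. We have $\phi(0)=0$, $\phi(y_1)\in(4/3-\epsilon,4/3)$ and $\phi(y_{\max})=8/3-E_0$. For $y_1\le a\le b\le y_{\max}$, adding up the variation of $\phi$ between the points $0,y_1,a,b,y_{\max}$ gives
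$$E\ge2\phi(y_1)-\phi(y_{\max})+2(\phi(b)-\phi(a)).$$
Hence $\phi(b)\le\phi(a)+2\epsilon$. It follows that $|u|\le2$, and that $u\ge-\frac12$ in the case of $\Sp^1\times\Sp^3$.

Let $y_2$ be the first point after $y_1$ where $u=\frac12$. Then $u\le\frac34$ beyond $y_2$. On $\Sp^4$, let $y_3$ be the first point after $y_2$ where $\phi=-4/3+\epsilon$. Then $u\le-\frac12$ beyond $y_3$, and the energy on $[0,y_3]$ is at least $4-3\epsilon$. This proves (1) and (3).

In both cases $\mu\ge c(\epsilon)>0$ on $[y_2,y_3]$, so $y_3-y_2\le C(\epsilon)$. Thus $f$ is comparable to $f(y_2)$ on this interval, and decays exponentially away from it. The lower bound on $\int f^4dy$ now gives (2).
\end{proof}

We take $\delta$ so small that $f<r_0$ on $[0,y_1]$ and $\mu\ge\frac14$ on $[0,1]$.

\begin{lem}\label{curv}
For a solution that is admissible on $[t_0,t_1)$, there is a constant $C$ such that
$$\sup_{M\times[t_0,t]}|Rm|\le C+C\sup_{[t_0,t]}\lambda^{-2}\qquad\text{for all }t\in[t_0,t_1).$$
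\end{lem}
\begin{proof}
Suppose the supremum $K$ on the left is attained at $(x,t')$. The curvature is bounded near $t_0$, so we may assume $t'-t_0\ge K^{-2}$. By \eqref{smoothing}, at time $t'$ we have $|Rm|\ge K/2$ within distance $d=cK^{-1/2}$ of the orbit of $x$, where $c$ is absolute. We may also assume that $d/\lambda(t')$ is small.

If this neighborhood meets $[0,y_3]$, then $f\ge c'\lambda$ on it. So $E\ge c''K^2d\lambda^3$, which bounds $K\lambda^2$. Otherwise it lies in the cap $[y_3,\infty)$, where $df/ds\le-\frac12$. The energy of the cap is then at least an absolute multiple of $K^2d^4=c^4$. This contradicts Lemma \ref{coarse}(3) if $\epsilon$ was chosen small enough.
\end{proof}

\begin{remark}\label{sharp}
A symmetric solution on $\Sp^1\times\Sp^3$ with $\int|Rm|^2dV<128\pi^2$ exists for all time. Indeed, $|h(u)|\le E(0)/2<4/3$, so $\mu$ is bounded below and $y_{\max}$ is bounded above. As the volume is constant, $f$ is bounded below. The first case of the preceding proof then bounds the curvature.
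\end{remark}

\subsection{The Biharmonic Heat Operator}
A \emph{test function} is a radial Schwartz function $\psi(r)$ on $\R^4$. On such functions $\Delta$ denotes the Euclidean Laplacian. We write
$$D=r\partial_r,\qquad(\phi,\psi)=\int_0^\infty\phi\psi\,r^3dr,\qquad\|\psi\|_n=\max_{j\le n}\,\sup\,(1+r)^n|\nabla^j\psi|.$$
Note that $r^4\Delta^2=D^2(D^2-4)$.

Let $G$ be the kernel of $e^{-\Delta^2}$, normalized by $(G,1)=1$. The kernel of $e^{-\theta\Delta^2}$ is $\theta^{-1}G(\theta^{-1/4}r)$. Fourier inversion gives $G(0)=\frac14\int_0^\infty e^{-\xi^4}\xi^3d\xi$, and differentiating in $\theta$ then yields
\begin{equation}\label{G0}
G(0)=\tfrac1{16},\qquad\Delta^{2k}G(0)=\tfrac{k!}{16}.
\end{equation}
For $j\ge0$, define
$$\cl A=-\Delta^2+\tfrac14D+\tfrac12,\qquad G_j=\Delta^jG,\qquad H_j=\frac{e^{\Delta^2}r^{2j}}{\Delta^jr^{2j}},\qquad\gamma_j=\frac{j+1}2.$$
Here $H_j$ is a polynomial of degree $2j$. We have
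$$\cl AG_j=-\gamma_jG_j,\qquad(G_i,H_j)=(\Delta^ie^{-\Delta^2}H_j)(0)=\delta_{ij}.$$
Fix $k\ge1$ for the rest of the paper, and set
$$J=2k-2,\qquad\gamma=\gamma_J=k-\tfrac12.$$

We need one more eigenfunction, which is singular at the origin:
$$G_*(r)=4\int_0^1\theta^{-1}G(\theta^{-1/4}r)\,d\theta=16\int_r^\infty G(x)\frac{dx}x,\qquad\gamma_*=-\tfrac12.$$
It decays rapidly, and $G_*+\log r$ is smooth on $\R^4$ by \eqref{G0}. Moreover,
\begin{equation}\label{Gstar}
DG_*=-16G,\qquad\Delta^2G_*=-4G\ \text{ for }r>0,\qquad(G_*,H_J)=\frac4{k!}.
\end{equation}
The last identity holds because $(e^{-\theta\Delta^2}H_J)(0)=(1-\theta)^{k-1}/(k-1)!$.

\begin{lem}\label{semigroup}
If a test function $\psi$ is orthogonal to $H_0,\dots,H_J$, then so is $e^{\theta\cl A}\psi$ for all $\theta\ge0$. For each $n$ there are $n'$ and $C$, independent of $\psi$ and $\theta$, such that
$$\|e^{\theta\cl A}\psi\|_n\le Ce^{-(\gamma+1/2)\theta}\|\psi\|_{n'}.$$
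\end{lem}
\begin{proof}
The Fourier transform of $e^{\theta\cl A}\psi$ is
$$e^{-\theta/2}\,e^{-(1-e^{-\theta})|\xi|^4}\,\hat\psi(e^{-\theta/4}\xi).$$
The orthogonality condition says that $\hat\psi=O(|\xi|^{2J+2})$, so it is preserved. The estimate is clear for $\theta\le1$. For $\theta\ge1$, Taylor's theorem bounds each $\xi$-derivative of $\hat\psi(e^{-\theta/4}\xi)$ by $Ce^{-(J+1)\theta/2}(1+|\xi|)^{2J+2}\|\psi\|_{n'}$. The middle factor absorbs all powers of $\xi$.
\end{proof}

\section{Strategy of the Proof of Theorem \ref{main}}\label{strategy}

This section is heuristic and is not used in the proof. Our model consists of two copies of flat $\R^4$ joined by a Schwarzschild neck of small radius $\lambda$. We close it up with pieces of the round sphere. Seen from one copy of $\R^4$, the neck is a point mass of scalar curvature, and to first order
$$\partial_t\left(S+\tfrac m2\delta_0\right)=-\Delta^2S,\qquad\frac d{dt}\left(\frac m2\log\frac1\lambda\right)\approx4S(0,t).$$
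Here $S(0,t)$ means the value outside the neck. So negative scalar curvature closes the neck. If $S$ is a homogeneous polynomial solution of $\partial_tS=-\Delta^2S$ with $S(0,t)=-(T-t)^{k-1}$, then $m$ vanishes like $(T-t)^k$, up to logarithms.

In parabolically rescaled variables this solution is a negative multiple of $e^{-\gamma\tau}H_J$. The modes $H_0,\dots,H_{J-1}$ decay more slowly. One further mode, detected by $G_*$, grows and shifts the singular time. We perturb the initial data in these $2k-1$ directions. We then show that the solution can leave a box around the expected behavior only in these directions, and use Brouwer's theorem to find one that never leaves.

The barrier and pseudolocality arguments of \cite{Stolarski} are not available here. Lemma \ref{coarse} controls the far region instead, and a polynomially weighted energy controls the intermediate scales. The main difficulty is that the $G_*$ mode interacts with the neck at leading order. We handle this by letting the weight grow logarithmically toward the neck, which forces the dissipation there to be small.

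\section{Setup}\label{setup}

\subsection{The Flow}
We place the intended singular time at $t=0$, write $t=-e^{-\tau}$, and start at $\tau=\tau_0\gg1$. Unless stated otherwise, $f,\lambda,m,S,P,Q$ and $ds$ now refer to the rescaled metric $e^{\tau/2}g(t)$. The quantities $y,u,\mu,v,E$ are scale invariant. Admissibility always refers to $g(t)$ itself. Equation \eqref{symflow} becomes
\begin{equation}\label{resflow}
\partial_\tau(ds)=(f^{-2}P+\tfrac14)\,ds,\qquad\partial_\tau f=f^{-1}Q+\tfrac14f.
\end{equation}
Set
$$\beta(\tau)=e^{-\gamma\tau}\tau^{-1/(2k-1)},\qquad\beta_0=\beta(\tau_0),\qquad\rho(\tau)=r_0e^{\tau/4},\qquad N=8k+8.$$
Fix a smooth cutoff $\omega:[0,\infty)\to[0,1]$ that equals $1$ on $[0,1]$ and $0$ on $[\frac32,\infty)$.

Two further constants, $r_1$ and $C_0$, appear below. The constant implied by $\lesssim$ depends only on $k$. The constant implied by $O(\cdot)$ may also depend on $r_1$ and $C_0$. We always assume that $\tau_0$ is large in terms of all of these.

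\subsection{The Initial Data}
Let $\cl I=\{*\}\cup\{0,\dots,J-1\}$, and let $\bp=(p_j)_{j\in\cl I}$ range over the ball
$$\mathbb B=\{\bp\in\R^{2k-1}:|\bp|\le\tfrac14\tau_0^{-1/4}\beta_0\}.$$
Define
$$S_\bp=-\beta_0H_J+\sum_{j=0}^{J-1}p_jH_j,$$
and let $m=\lambda^2$ be the small solution of
\begin{equation}\label{initm}
\frac m4\log\frac1m=p_*-(S_\bp,G_*).
\end{equation}
By \eqref{Gstar}, the right side is $\frac4{k!}\beta_0(1+O(\tau_0^{-1/4}))$. So $m$ exists, and
\begin{equation}\label{initm2}
m=c_k\frac{\beta_0}{\tau_0}\big(1+O(\tau_0^{-1/4})\big),\qquad c_k=\frac{16}{\gamma\,k!}.
\end{equation}
Let $r_1>0$ be small and put $\ell=e^{\tau_0/4}$. Define
$$\cl M(r)=\omega\Big(\frac r{r_1\ell}\Big)\Big(m+2\int_\lambda^rS_\bp(x)x^3dx\Big)+\Big(1-\omega\Big(\frac r{r_1\ell}\Big)\Big)\frac{r^4}{\ell^2}.$$
The rescaled initial metric is given by the increasing solution of
$$\Big(\frac{df}{ds}\Big)^2=1-\frac{\cl M(f)}{f^2},\qquad f(0)=\lambda.$$
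Once $f\ge\frac32r_1\ell$, this metric is round of radius $\ell$. We continue the round metric to its equator if $M=\Sp^1\times\Sp^3$, and to the opposite pole if $M=\Sp^4$. We then double. Parametrizing proportionally to arclength places all these metrics on the same manifold.

\begin{lem}\label{initial}
If $r_1$ is small, the unrescaled initial metrics are smooth and admissible, depend continuously on $\bp\in\mathbb B$, and satisfy $E\le E_0+Cr_1^4$ with $C$ absolute.
\end{lem}
\begin{proof}
By \eqref{ode}, $S=\partial_r\cl M/(2r^3)$ at $r=f$. In particular, $S=S_\bp(f)$ where $f\le r_1\ell$ near $\Sigma$. For $r\le\ell$ we have $\ell^2|S_\bp|\lesssim\tau_0^{-1/(2k-1)}$. Hence $|S|\le C\ell^{-2}$ for $\lambda\le r\le2r_1\ell$, and there
$$r^2-\cl M(r)=(r^2-\lambda^2)(1+e(r)),\qquad|e(r)|\le Cr_1^2.$$
So $1-\cl M/r^2$ has a simple zero at $\lambda$ and is then positive. Therefore $f$ is a smooth even function of $s$ that depends continuously on $\bp$.

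On this region $\int v^2dy=\int S^2f^3ds\le Cr_1^4$. Since $u'^2+\mu^2=v^2+2\mu u'$, the region contributes at most $\frac43+Cr_1^4$ to $E$. The round part contributes at most $E_0-\frac43$.

A unit hemisphere has $\int f^4dy=\frac23$, which gives the volume condition. Finally, $v\to0$ on $[0,y_1]$ as $\tau_0\to\infty$, so $u\to\tanh y$ there by \eqref{ode}.
\end{proof}

\subsection{Definition of the Box}
Suppose $g(t)$ is admissible. Let $y_0\in(y_1,y_2)$ be the point where $f=2\rho$, and put $\cl N=[0,y_0]$.

Let $\epsilon_1>0$ be a small constant, to be fixed in Proposition \ref{energyineq}. Choose a smooth, positive, decreasing function $X$ with
$$X(r)=1+\epsilon_1\log(1/r)\ \text{ for }r\le1,\qquad X(r)=r^{-N}\ \text{ for }r\ge2.$$
Choose a smooth nondecreasing function $\sigma(x)\le x$ that equals $x$ on $[0,1]$ and is constant on $[\frac32,\infty)$. Let $\chi=X(\rho\,\sigma(f/\rho))$ on $\cl N$, extended as a constant beyond $y_0$. Define
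$$Z^2=\int_0^{y_{\max}}\chi v^2dy,\qquad V^2=\int_0^{y_{\max}}\chi(P^2+3Q^2)\,dy.$$

If $\psi$ is a test function or $\psi=G_*$, put $\tilde\psi=\omega(r/\rho)\psi$ and
\begin{align*}
\langle S,\psi\rangle&=\int_{\cl N}\tilde\psi(f)\,S\,uf^4dy,\\
U[\psi]=U_\tau[\psi]&=\int_0^\infty rD\tilde\psi\,dr-\int_{\cl N}f\,(D\tilde\psi)(f)\,ds.
\end{align*}
The functional $U$ compares $ds$ with $df$. It will play the role of $S+\frac m2\delta_0$, but it contains no derivatives of the metric. The modes are
$$a_j=U[G_j],\qquad\ba=(a_j)_{j\in\cl I},\qquad b=-a_J.$$

\begin{definition}
Let $C_0$ be a large constant, to be fixed in Proposition \ref{improve}, and let
$$\Theta(\tau)=\max\left\{\frac Z{C_0\beta},\ 10\Big|\frac b\beta-1\Big|,\ 5\Big|\frac{\tau m}{c_k\beta}-1\Big|,\ \frac{\tau^{1/4}|\ba|}\beta\right\}.$$
A solution lies in the \emph{box} $\cl B$ at time $\tau$ if it is admissible and $\Theta(\tau)\le2$.
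\end{definition}

\section{Preliminary Estimates}\label{ests}

Sections \ref{ests}--\ref{modes} concern a solution at a time $\tau\ge\tau_0$ when it lies in $\cl B$. They use only admissibility and the bounds on $Z$ and $m$. The bound on $m$ gives
\begin{equation}\label{Lambda}
\Lambda:=\log(1/\lambda)=\tfrac12\gamma\tau+O(\log\tau).
\end{equation}
By Lemma \ref{coarse},
\begin{equation}\label{growth}
f(a)^2\lesssim e^{-(y-a)}f(y)^2\qquad\text{for }0\le a\le y\le y_0.
\end{equation}
Let $\bar y\in\cl N$ be the point where $f=1$. Then $y_1+1\le\bar y\lesssim\tau$.

\begin{lem}\label{geometry}
We have $|u-\tanh y|\lesssim Z$ on $[0,y_1]$, and
\begin{equation}\label{mubound}
|\mu|+|1-u|\lesssim mf^{-2}+Z(1+f)^{N/2}\qquad\text{on }\cl N.
\end{equation}
Consequently,
\begin{equation}\label{muL2}
\int_{\cl N}\big(\mu^2+(1-u)^2\big)f^4(1+f)^{-N-5}dy\lesssim m^2\tau+Z^2=O(\beta^2).
\end{equation}
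\end{lem}
\begin{proof}
The difference $d=u-\tanh y$ satisfies $d'=-(u+\tanh y)d-v$ and $d(0)=0$, which gives the first claim. By \eqref{ode},
$$\mu(y)=\frac m{f(y)^2}+2\int_0^y\frac{f(a)^2}{f(y)^2}\,u(a)v(a)\,da.$$
Now \eqref{mubound} follows from \eqref{growth}, the Cauchy--Schwarz inequality, and the bounds $\chi\gtrsim(1+f)^{-N}$ and $u\ge-\delta$ on $\cl N$. Integrating \eqref{mubound} gives \eqref{muL2}.
\end{proof}

We measure the dissipation on the region $f\le1$, and near the neck, by
$$V_1^2=\int_0^{\bar y}(P^2+Q^2)\,dy\le V^2,\qquad V_0^2=\int_0^{\bar y}e^{-y}(P^2+Q^2)\,dy.$$

\begin{lem}[Estimates on the Neck]\label{neck}
With constants independent of $\epsilon_1$,
\begin{gather}
\|S'\|_{L^2(0,\bar y)}+\|S'\|_{L^\infty(0,\bar y)}\lesssim V_1,\label{n1}\\
|S(y)|\lesssim(Z+V_1)(1+\bar y-y)^{1/2}\qquad\text{for }y\le\bar y,\label{n2}\\
\int_0^{\bar y}S^2\big(|\mu|+|v|+v^2\big)\,dy\lesssim Z^2+V_1^2.\label{n3}
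\end{gather}
With a constant that depends on $\epsilon_1$,
\begin{equation}\label{n4}
\int_0^{\bar y}|S|\big(|\mu|+|v|\big)\,dy\lesssim\tau^{-1/2}(Z+V).
\end{equation}
\end{lem}
\begin{proof}
By \eqref{trace}, \eqref{growth} and $S'(0)=0$,
\begin{equation}\label{conv}
|S'(y)|\lesssim\int_0^ye^{-(y-a)}|P+3Q|(a)\,da.
\end{equation}
Young's convolution inequality gives \eqref{n1}, and also $\int_0^{\bar y}e^{-y}S'^2dy\lesssim V_0^2$. Since $f\ge e^{-2}$ on $[\bar y-1,\bar y]$, we have $\|S\|_{L^2(\bar y-1,\bar y)}\lesssim Z$. Together with \eqref{n1}, this gives \eqref{n2}.

On $[0,1]$ we have $\mu\ge\frac14$ and $3\mu S=3uS'+\frac32vS-P$. Hence
$$\|S\|_{L^\infty(0,1)}\le\|S\|_{L^2(0,1)}+\|S'\|_{L^2(0,1)}\lesssim V_0+Z\|S\|_{L^\infty(0,1)}.$$
As $Z$ is small, $|S(0)|\lesssim V_0$. Integration by parts then yields
$$\int_0^{\bar y}e^{-y}S^2dy\le2S(0)^2+4\int_0^{\bar y}e^{-y}S'^2dy\lesssim V_0^2.$$

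On $[0,\bar y]$ we have $\chi\ge1$. So $\|v\|_{L^2}\le Z$ and $|\mu|\lesssim e^{-y}+Z$ there, with a constant independent of $\epsilon_1$. By \eqref{n2}, the left sides of \eqref{n3} and \eqref{n4} are bounded by multiples of
$$V_0^2+\tau^2Z(Z+V_1)^2\qquad\text{and}\qquad V_0+\tau^{3/2}Z(Z+V_1),$$
respectively. Since $\tau^2Z\le1$, this proves \eqref{n3}.

For \eqref{n4}, it remains to show that $V_0^2\lesssim V^2/\tau$. If $y\le\Lambda/4$, then $f\le\lambda^{1/2}$ and so $\chi\ge\epsilon_1\Lambda/2$. If $\Lambda/4\le y\le\bar y$, then $\tau e^{-y}\le1\le\chi$. In both cases $e^{-y}\lesssim\chi/\tau$.
\end{proof}

\section{The Weighted Energy Inequality}\label{energy}

\begin{prop}\label{energyineq}
There are a choice of $\epsilon_1>0$ and finitely many functions $\psi_i\in C_c^\infty(0,\infty)$, all depending only on $k$, such that in $\cl B$
$$\frac d{d\tau}Z^2+\frac14V^2\le-(2\gamma+1)Z^2+\sum_i\langle S,\psi_i\rangle^2.$$
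\end{prop}
\begin{proof}
On $\cl N$, regard $\chi$ as a function of $f$, so that $\chi'=uD\chi$ and $\chi''=u^2D^2\chi+u'D\chi$. By \eqref{resflow},
$$\partial_\tau\chi=f^{-2}Q\,D\chi+\tfrac14(DX)(\rho\,\sigma(f/\rho)).$$
The last term is nonpositive. Outside $\cl N\cap\{f\le2\}$ it equals $-\frac N4\chi=-(2\gamma+3)\chi$. By \eqref{PQ},
$$\cl P(\chi S)=\chi P+3u\chi'S,\qquad\cl Q(\chi S)=\chi Q+2\chi'S'+(\chi''+u\chi')S.$$
Rescaling does not change $S^2dV$. Therefore \eqref{variation} gives
\begin{equation}\label{Zid}
\frac d{d\tau}Z^2\le-\frac23V^2-(2\gamma+3)Z^2+C\int_{\cl N\cap\{f\le2\}}\chi v^2dy+\int_{\cl N}\cl R\,dy,
\end{equation}
where
$$\cl R=-D\chi\,\big[2u^2(P+Q)S+4uQS'+(2u'-v)QS\big]-2u^2(D^2\chi)QS.$$

\emph{The region $f\le1$.} Here $D\chi=-\epsilon_1$ and $D^2\chi=0$. Write $u^2=1-\mu$ and $u'=\mu-v$. By \eqref{n1}, \eqref{n3} and the boundedness of $\mu$, every term in the bracket other than $2(P+Q)S$ has $L^1$ norm at most $C(Z^2+V_1^2)$. For the remaining term, we use $P+Q=S''+4uS'+(v-2\mu)S$ to obtain
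$$\int_0^{\bar y}(P+Q)S\,dy=(SS'+2uS^2)(\bar y)-\int_0^{\bar y}S'^2dy+\int_0^{\bar y}(3v-4\mu)S^2dy.$$
By \eqref{n1}--\eqref{n3}, this obeys the same bound. The constant $C$ is independent of $\epsilon_1$, so we can fix $\epsilon_1$ such that
$$\int_0^{\bar y}\cl R\,dy\le\tfrac16(Z^2+V^2).$$

\emph{The region $f\ge1$.} Here $|D\chi|+|D^2\chi|\lesssim\chi$, so
$$|\cl R|\lesssim\chi\,(|P|+|Q|)(|S'|+|S|+|v||S|).$$
Divide $[\bar y,y_0]$ into intervals $I$ of length between $1$ and $2$. On each, $\chi$ varies by a bounded factor and $\|v\|_{L^2(I)}^2\le2E$. Since $S''+2uS'=\frac13(P+3Q)$, interpolation gives, for every $\kappa>0$,
\begin{equation}\label{interp}
\|S'\|_{L^2(I)}+\|S\|_{L^\infty(I)}\le\kappa\|P+3Q\|_{L^2(I)}+C_\kappa\|S\|_{L^2(I)}.
\end{equation}
Summing over $I$ and using $S=f^{-2}v$, we get
$$\int_{\bar y}^{y_0}\cl R\,dy\le\tfrac16V^2+C\int_{\bar y}^{y_0}\chi f^{-4}v^2dy.$$
Choose $r_3\ge2$ with $Cr_3^{-4}\le\frac12$. Then \eqref{Zid} becomes
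\begin{equation}\label{Z2}
\frac d{d\tau}Z^2\le-\frac13V^2-(2\gamma+2)Z^2+C\int_{\cl N\cap\{f\le r_3\}}\chi v^2dy.
\end{equation}

\emph{The local term.} By \eqref{growth} and \eqref{n2}, for small $r_2>0$,
$$\int_{\cl N\cap\{f\le r_2\}}\chi v^2dy\lesssim(Z^2+V^2)\int_{\cl N\cap\{f\le r_2\}}f^4(1+|\log f|)^2dy\lesssim r_2^3(Z^2+V^2).$$
Fix $r_2$ so that this part contributes at most $\frac1{24}(Z^2+V^2)$ to \eqref{Z2}.

Where $r_2\le f\le r_3$, we have $\frac12\le u\le2$, so $r=f$ is a coordinate. By \eqref{n1} and \eqref{interp}, $\|S\|_{H^1(r_2,r_3)}\lesssim Z+V$. For every $\kappa>0$, the Poincar\'e inequality on short subintervals provides finitely many $\psi_i\in C_c^\infty(r_2,r_3)$ such that
$$\|\phi\|_{L^2(r_2,r_3)}^2\le\kappa\|\phi\|_{H^1(r_2,r_3)}^2+\sum_i(\phi,\psi_i)^2\qquad\text{for all }\phi\in H^1(r_2,r_3).$$
For $\phi=S$ we have $(\phi,\psi_i)=\langle S,\psi_i\rangle$. Taking $\kappa$ small and multiplying the $\psi_i$ by a constant completes the proof.
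\end{proof}

\section{Behavior of the Modes}\label{modes}

\begin{lem}\label{U}
There is $n_0=n_0(k)$ such that, in $\cl B$, every test function $\psi$ satisfies
\begin{align}
U[\psi]&=\langle S,\psi\rangle+\tfrac m2\psi(0)+O(\beta^2\|\psi\|_{n_0}),\label{static}\\
\tfrac d{d\tau}U[\psi]&=U[\cl A\psi]+\tfrac m2\Delta^2\psi(0)+O(\beta^2\|\psi\|_{n_0}).\label{dynamic}
\end{align}
Moreover,
\begin{align}
a_*&=\langle S,G_*\rangle+\tfrac12m\Lambda+O(\beta/\tau),\label{static*}\\
\tfrac d{d\tau}a_*&=\tfrac12a_*+O\big(\tau^{-1/2}(\beta+V)\big).\label{dynamic*}
\end{align}
\end{lem}
\begin{proof}
We first derive two exact identities, valid for test functions and for $G_*$. Integrals in $y$ are over $\cl N$, and functions of $r$ in them are evaluated at $f$.

Changing variables gives $\int_\lambda^\infty rD\tilde\psi\,dr=\int f^2uD\tilde\psi\,dy$. By \eqref{ode},
$$\langle S,\psi\rangle=\frac12\int\tilde\psi\,(f^2\mu)'dy=-\frac m2\psi(\lambda)-\frac12\int f^2u\mu D\tilde\psi\,dy.$$
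Since $1-u-\frac12u\mu=\frac12(1-u)^2(2+u)$, we obtain
\begin{equation}\label{id1}
U[\psi]=\langle S,\psi\rangle+\frac m2\psi(\lambda)+\int_0^\lambda rD\psi\,dr-\frac12\int(1-u)^2(2+u)f^2D\tilde\psi\,dy.
\end{equation}

Next we differentiate $U[\psi]$ using \eqref{resflow}. Because $(\partial_\tau+\frac14D)\,\omega(r/\rho)=0$,
$$\frac d{d\tau}U[\psi]=U[\tfrac14D\psi+\tfrac12\psi]-\int\big(PD\tilde\psi+Q(D^2+D)\tilde\psi\big)\,dy.$$
Put $A=(D^3-4D)\tilde\psi$ and $B=\frac12(D^2-2D)\tilde\psi$. Insert \eqref{PQ} and integrate the $S''$ term by parts. The last term, with its sign, becomes $\int(AuS'+B(v-2\mu)S)\,dy$. A second integration by parts gives
\begin{equation}\label{id2}
\frac d{d\tau}U[\psi]=U[\tfrac14D\psi+\tfrac12\psi]+\int S\big(-u^2DA+(v-\mu)A+(v-2\mu)B\big)\,dy.
\end{equation}
There are no boundary terms, since $u(0)=S'(0)=0$. Note that $DA=r^4\Delta^2\tilde\psi$.

Now let $\psi$ be a test function. The operators defining $A$ and $B$ annihilate $1$ and $r^2$. Hence, for $n_0$ large,
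$$r^{-2}|D\tilde\psi|+r^{-4}(|A|+|DA|+|B|)\lesssim\|\psi\|_{n_0}(1+r)^{-N-5}.$$
So \eqref{static} follows from \eqref{id1} and \eqref{muL2}. Also, by \eqref{muL2} and the Cauchy--Schwarz inequality,
$$\int f^2|v|\big(|v|+|\mu|+|1-u|\big)(1+f)^{-N-5}dy=O(\beta^2).$$
Terms in which a derivative falls on $\omega(r/\rho)$ are supported where $f\ge\rho$, and are $O(\beta^2\|\psi\|_{n_0})$ if $n_0$ is large. The integral in \eqref{id2} therefore equals $-\langle S,\Delta^2\psi\rangle+O(\beta^2\|\psi\|_{n_0})$. Applying \eqref{static} to $\Delta^2\psi$ and increasing $n_0$ gives \eqref{dynamic}.

For $\psi=G_*$, the same bounds hold for $r\ge1$. For $r\le1$ we have $|DG_*|+|A|+|B|\lesssim1$ and $|DA|\lesssim r^4$. Moreover, $G_*(\lambda)=\Lambda+O(1)$, and $\int_0^{\bar y}(1-u)^2f^2dy\lesssim m+Z^2$ by \eqref{mubound}. So \eqref{id1} gives \eqref{static*}. By \eqref{id2} and \eqref{Gstar},
$$\frac d{d\tau}a_*=\frac12a_*-4U[G]+4\langle S,G\rangle+O\Big(\beta^2+\int_0^{\bar y}|S|(|v|+|\mu|)\,dy\Big).$$
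Now \eqref{dynamic*} follows from \eqref{static} and \eqref{n4}.
\end{proof}

Taking $\psi=G_j$ and using \eqref{G0}, we obtain the equations for the modes.

\begin{cor}\label{odes}
For $j\in\cl I$, let $e_j=\frac d{d\tau}a_j+\gamma_ja_j$. In $\cl B$,
$$e_j=O\big(\tau^{-1/2}(\beta+V)\big),\qquad\frac{db}{d\tau}=-\gamma b-\frac{k!}{32}\,m+O(\beta^2).$$
\end{cor}

\section{Proof of Theorem \ref{main}}\label{proof}

\subsection{Estimates on the Initial Data}

\begin{lem}\label{start}
For every $\bp\in\mathbb B$, we have $Z(\tau_0)\lesssim\beta_0$ and
$$\ba(\tau_0)=\bp+O(\beta_0/\tau_0),\qquad b(\tau_0)=\beta_0+O(\beta_0/\tau_0).$$
Moreover, after increasing $n_0$, every test function satisfies
\begin{equation}\label{U0}
U_{\tau_0}[\psi]=(S_\bp,\psi)+O(\|\psi\|_{n_0}\beta_0/\tau_0).
\end{equation}
In particular, $\Theta(\tau_0)\le\frac12$ if $C_0$ is large in terms of $k$.
\end{lem}
\begin{proof}
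On $\cl N\cap\{f\le\min(r_0,r_1)\ell\}$, we have $S=S_\bp(f)$, and $|S_\bp|\lesssim\beta_0(1+r)^{4k-4}$. This region contributes at most $C\beta_0^2$ to $Z^2$. The rest of the manifold contributes $O(\ell^{-N})=o(\beta_0^2)$.

Together with \eqref{initm2}, this shows that Lemma \ref{U} applies at $\tau_0$. Changing variables to $r=f$, we see that $\langle S,\psi\rangle$ and $(S_\bp,\psi)$ differ only by integrals over $r\le\lambda$ and $r\ge\min(r_0,r_1)\ell$. These are $O(\beta_0^2\|\psi\|_{n_0})$ for test functions and $O(\beta_0^2)$ for $G_*$. So \eqref{static} gives \eqref{U0}, which contains the claims about $a_0,\dots,a_J$. The claim about $a_*$ follows from \eqref{static*} and \eqref{initm}.
\end{proof}

\subsection{Exiting the Box}

\begin{prop}\label{improve}
There are $C_0$ and $\alpha>0$, depending only on $k$, with the following property. Suppose the solution with parameter $\bp\in\mathbb B$ lies in $\cl B$ throughout $[\tau_0,\tau_1]$. Then, on this interval, the first three entries in the definition of $\Theta$ are at most $\frac12$, and
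\begin{equation}\label{law}
\frac d{d\tau}\frac b\beta=O(\tau^{-1-\alpha}),\qquad\frac{\tau m}{c_k\beta}=\frac b\beta+O(\tau^{-\alpha}).
\end{equation}
Furthermore, for $j\in\cl I$ and $\tau\in[\tau_0,\tau_1]$,
\begin{equation}\label{tail}
\int_\tau^{\tau_1}e^{\gamma_j(\theta-\tau)}|e_j(\theta)|\,d\theta=O\big(\tau^{-1/2}\beta(\tau)\big).
\end{equation}
\end{prop}
\begin{proof}
\emph{The stable modes.} Decompose a test function as
$$\psi=\sum_{j=0}^J(\psi,H_j)G_j+\psi^\perp,$$
so that $\psi^\perp$ is orthogonal to $H_0,\dots,H_J$. By \eqref{dynamic} and Lemma \ref{semigroup}, there is $n_1=n_1(k)$ such that
$$\frac d{d\theta}U_\theta\big[e^{(\tau-\theta)\cl A}\psi^\perp\big]=O\Big(e^{-(\gamma+1/2)(\tau-\theta)}\,\frac{\beta(\theta)}\theta\,\|\psi\|_{n_1}\Big).$$
At $\theta=\tau_0$, the quantity being differentiated satisfies the same bound. This follows from \eqref{U0}, because $e^{(\tau-\tau_0)\cl A}\psi^\perp$ is orthogonal to $S_\bp$. The function $e^{(\gamma+1/4)\theta}\beta(\theta)/\theta$ is increasing, so integration gives $U_\tau[\psi^\perp]=O(\|\psi\|_{n_1}\beta/\tau)$. With \eqref{static} and the bound on $\ba$ in $\cl B$, we conclude that
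\begin{equation}\label{profile}
\langle S,\psi\rangle=-b\,(\psi,H_J)+O\big(\tau^{-1/4}\beta\|\psi\|_{n_1}\big).
\end{equation}

\emph{The energy.} Apply \eqref{profile} to the functions $\psi_i$ of Proposition \ref{energyineq}. For $\tau_0$ large, we get $\sum_i\langle S,\psi_i\rangle^2\le C_1^2\beta^2$, where $C_1$ depends only on $k$ and not on $C_0$. By Lemma \ref{start}, we may also assume $Z(\tau_0)\le C_1\beta_0$. Proposition \ref{energyineq} now gives
$$\frac d{d\tau}\frac{Z^2}{\beta^2}+\frac{V^2}{4\beta^2}\le-\frac12\frac{Z^2}{\beta^2}+C_1^2.$$
Hence $Z\le\sqrt2\,C_1\beta$. We take $C_0=3C_1$, so that $Z\le\frac12C_0\beta$.

The same inequality shows that $\int V^2\beta^{-2}d\tau\lesssim1$ over every subinterval of length at most one. Since $\gamma_j\le\gamma-\frac12$ for $j\in\cl I$, Corollary \ref{odes} and summation over such subintervals give \eqref{tail}.

\emph{The neck radius.} Let $\alpha=1/(4n_1+4)$ and $\nu=\tau^{-\alpha}$. The test function $\psi=(1-\omega(r/\nu))G_*$ satisfies $\|\psi\|_{n_1}\lesssim\nu^{-n_1}|\log\nu|$. By the Cauchy--Schwarz inequality and \eqref{growth},
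$$|\langle S,G_*\rangle-\langle S,\psi\rangle|\lesssim\nu Z,\qquad|(G_*-\psi,H_J)|\lesssim\nu.$$
Thus \eqref{profile} and \eqref{Gstar} give
$$\langle S,G_*\rangle=-\frac{4b}{k!}+O(\beta\tau^{-\alpha}\log\tau).$$
Replace $\alpha$ by $\alpha/2$. Then \eqref{static*} and the bound on $a_*$ yield
$$m\Lambda=\frac{8b}{k!}+O(\tau^{-\alpha}\beta).$$
By \eqref{Lambda}, this is the second assertion in \eqref{law}. Inserting it into Corollary \ref{odes}, and using $c_kk!/32=1/(2k-1)$, we find
$$\frac{db}{d\tau}=-\Big(\gamma+\frac1{(2k-1)\tau}\Big)b+O(\tau^{-1-\alpha}\beta).$$
The function $\beta$ solves this equation without the error term, so the first assertion in \eqref{law} follows. With Lemma \ref{start}, both $b/\beta$ and $\tau m/(c_k\beta)$ equal $1+O(\tau_0^{-\alpha})$. This bounds the second and third entries of $\Theta$.
\end{proof}

Let $\tau^*(\bp)\in(\tau_0,\infty]$ be the supremum of the times $\tau_1$ such that the solution exists and lies in $\cl B$ on $[\tau_0,\tau_1]$.

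\begin{lem}\label{exit}
If $\tau^*(\bp)<\infty$, then the solution exists and is admissible slightly beyond $\tau^*$, and $\Theta(\tau^*)=2$.
\end{lem}
\begin{proof}
The radius of $\Sigma$ is bounded below on $[\tau_0,\tau^*)$. By Lemma \ref{curv} and Theorem \ref{streets}, the solution extends smoothly beyond $\tau^*$.

The energy and volume conditions for admissibility are preserved by the flow. On $[\tau_0,\tau^*)$, the unrescaled radius of $\Sigma$ is at most $\delta/2$, and $|u-\tanh y|\le\delta/2$ on $[0,y_1]$ by Lemma \ref{geometry}. These bounds persist at $\tau^*$, and $u(y_1)>0$ forces $y_{\max}>y_1$. Admissibility is an open condition and $\Theta$ is continuous on admissible metrics, so the lemma follows.
\end{proof}

\subsection{Completing the Proof}
We control $e_*$ only after integration in time, so the exit time need not be continuous in $\bp$. We therefore replace the exit map of \cite{Stolarski} by a truncated version. Define
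$$\zeta(\bp,\tau)=\min\Big\{1,\ \big(3-2\max_{[\tau_0,\tau]}\Theta\big)_+\Big\}\qquad\text{for }\tau<\tau^*(\bp).$$
Extend $\zeta$ and $\zeta e_j$ by zero for $\tau\ge\tau^*(\bp)$. Let $\Phi:\mathbb B\to\R^{2k-1}$ have components
$$\Phi_j(\bp)=a_j(\tau_0)+\int_{\tau_0}^\infty e^{\gamma_j(\theta-\tau_0)}\zeta(\bp,\theta)\,e_j(\theta)\,d\theta,\qquad j\in\cl I.$$

\begin{lem}\label{zero}
The map $\Phi$ is continuous and has a zero in $\mathbb B$.
\end{lem}
\begin{proof}
Fix $(\bp,\tau)$. If $\tau\le\tau^*(\bp)$, then Lemma \ref{exit} and continuous dependence show that nearby solutions exist and are admissible slightly beyond $\tau$. The formula for $\zeta$ remains valid for them past their exit times, where it gives zero. So $\zeta e_j$ is continuous at $(\bp,\tau)$.

If $\tau>\tau^*(\bp)$, then nearby solutions have $\Theta>\frac32$ at time $\tau^*(\bp)$. So $\zeta e_j$ vanishes near $(\bp,\tau)$.

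By \eqref{tail}, the integrals defining $\Phi$ converge uniformly in $\bp$. Hence $\Phi$ is continuous. By Lemma \ref{start} and \eqref{tail},
$$|\bp-\Phi(\bp)|=O(\tau_0^{-1/2}\beta_0).$$
Thus $\bp\mapsto\bp-\Phi(\bp)$ maps $\mathbb B$ into itself, and Brouwer's theorem gives a fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose $r_1$ so small that Lemma \ref{initial} gives assertion (4). Take $\tau_0$ large, and let $\bp$ be a zero of $\Phi$. We claim that the corresponding solution has $\Theta<1$ for all $\tau\ge\tau_0$.

If not, Lemmas \ref{start} and \ref{exit} give a first time $\tau\in(\tau_0,\tau^*)$ at which $\Theta=1$. On $[\tau_0,\tau]$ we have $\zeta=1$, and so
$$e^{\gamma_j(\tau-\tau_0)}a_j(\tau)=a_j(\tau_0)+\int_{\tau_0}^\tau e^{\gamma_j(\theta-\tau_0)}\zeta e_j\,d\theta.$$
Since $\Phi_j(\bp)=0$, estimate \eqref{tail} implies
$$a_j(\tau)=-\int_\tau^\infty e^{\gamma_j(\theta-\tau)}\zeta e_j\,d\theta=O\big(\tau^{-1/2}\beta(\tau)\big)\qquad\text{for }j\in\cl I.$$
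The fourth entry of $\Theta(\tau)$ is therefore at most $\frac12$. The other three are at most $\frac12$ by Proposition \ref{improve}. This contradicts $\Theta(\tau)=1$ and proves the claim. In particular, $\tau^*=\infty$.

By \eqref{law}, $b/\beta$ converges to a positive limit, and hence so does $\tau m/\beta$. Return to the unrescaled flow, and translate time so that $T-t=e^{-\tau}$ with $T=e^{-\tau_0}$. Then
$$\lambda(t)^2=e^{-\tau/2}m=(c+o(1))\,e^{-k\tau}\tau^{-2k/(2k-1)},$$
which is assertion (1).

Planes tangent to $\Sigma$ have sectional curvature $\lambda(t)^{-2}$. This gives the lower bound in (2). The upper bound follows from Lemma \ref{curv} and (1).

Finally, by Lemma \ref{curv}, (1) and \eqref{smoothing}, all derivatives of the curvature of $\lambda(t)^{-2}g(t)$ stay bounded as $t\nearrow T$. Since $Z\to0$, \eqref{ode} shows that $u\to\tanh y$ and $f/\lambda\to\cosh y$ locally uniformly in $y$. The curvature bounds control all $y$-derivatives of $u$ on compact sets, so the convergence is smooth. This proves (3).
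\end{proof}

\appendix
\section{Constants}\label{constants}
The constants are chosen in the following order.
\begin{itemize}
\item $\epsilon,y_1,r_0,\delta$ are absolute and define admissible metrics.
\item $k$ selects the blow-up rate and determines $J,\gamma,N,c_k$.
\item $\epsilon_1$ is the coefficient of the logarithm in the weight. It is followed by $r_3$, $r_2$ and the $\psi_i$ in Proposition \ref{energyineq}.
\item $n_0,n_1$ are orders of Schwartz norms, and $n_1$ determines $\alpha$.
\item $C_1$ and $C_0=3C_1$ bound $Z/\beta$. They depend only on $k$.
\item $r_1$ is the radius at which the model is grafted into the unit sphere. It depends on $\eta$.
\item $\tau_0$ is chosen last.
\end{itemize}

\begin{thebibliography}{CLSZ26}
\bibitem[AV97]{AV} S. B. Angenent and J. J. L. Vel\'azquez, \emph{Degenerate neckpinches in mean curvature flow}, J. Reine Angew. Math. 482 (1997).
\bibitem[BH15]{BH} E. Bahuaud and D. Helliwell, \emph{Uniqueness for some higher-order geometric flows}, Bull. Lond. Math. Soc. 47 (2015).
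\bibitem[BHK03]{BHK} J. B. van den Berg, J. Hulshof, and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).
\bibitem[Bou10]{Bour} V. Bour, \emph{Fourth order curvature flows and geometric applications}, arXiv:1012.0342.
\bibitem[CLSZ26]{CLSZ} J. Chen, T.-K. Lee, A. Sun, and X. Zhao, \emph{Closed mean curvature flows with prescribed tangent flows}, arXiv:2607.23879.
\bibitem[CMS26]{CMS} H. Chen, L. Ma, and L. Sheng, \emph{Chern scalar curvature and finite-time singularities of the conformal Chern--Calabi flow}, arXiv:2611.01623.
\bibitem[Ope26]{OAI} OpenAI, \emph{A finite-time singularity of Calabi flow on projective space}, preprint (2026), github.com/openai/math.
\bibitem[R{\aa}d92]{Rade} J. R{\aa}de, \emph{On the Yang--Mills heat equation in two and three dimensions}, J. Reine Angew. Math. 431 (1992).
\bibitem[RS14]{RS} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).
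\bibitem[SS26]{SS} M. Stolarski and W.-B. Su, \emph{Finite-time singularities of Lagrangian mean curvature flow with quantitatively precise dynamics}, arXiv:2607.03152.
\bibitem[Sto22]{Stolarski} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv preprint (2022).
\bibitem[Str08]{Str08} J. Streets, \emph{The gradient flow of $\int_M|Rm|^2$}, J. Geom. Anal. 18 (2008).
\bibitem[Str11]{Str11} J. Streets, \emph{The gradient flow of the $L^2$ curvature energy near the round sphere}, Adv. Math. 231 (2012).
\bibitem[Str13a]{Str13a} J. Streets, \emph{The long time behavior of fourth order curvature flows}, Calc. Var. Partial Differential Equations 46 (2013).
\bibitem[Str13b]{Str13b} J. Streets, \emph{Collapsing in the $L^2$ curvature flow}, Comm. Partial Differential Equations 38 (2013).
\bibitem[Str16]{Str16} J. Streets, \emph{A concentration-collapse decomposition for $L^2$ flow singularities}, Comm. Pure Appl. Math. 69 (2016).
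\bibitem[Stru94]{Struwe} M. Struwe, \emph{The Yang--Mills flow in four dimensions}, Calc. Var. Partial Differential Equations 2 (1994).
\bibitem[Wal19]{Waldron} A. Waldron, \emph{Long-time existence for Yang--Mills flow}, Invent. Math. 217 (2019).
\bibitem[Wa\.z47]{Waz} T. Wa\.zewski, \emph{Sur un principe topologique de l'examen de l'allure asymptotique des int\'egrales des \'equations diff\'erentielles ordinaires}, Ann. Soc. Polon. Math. 20 (1947).
\bibitem[Whe26]{Wheeler} G. Wheeler, \emph{Pinchoff by surface diffusion}, arXiv:2608.21882.
\end{thebibliography}

\end{document}
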